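\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{Construction}{Construction}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bfa}{{\boldsymbol a}}
\newcommand{\bfc}{{\boldsymbol c}}
\newcommand{\bfg}{{\boldsymbol g}}
\newcommand{\bfu}{{\boldsymbol u}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Po}{\mathrm{Po}}

\begin{document}

\title{Tur\'an Densities of $r$-Graphs on $r+1$ Vertices\\ from Lifted Group Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the order of magnitude of the Tur\'an density of every
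$r$-uniform hypergraph on $r+1$ vertices. If $H_k^r$ is the one with $k$ edges,
we show that
\[
\frac{k-2}{29r}\le \pi(H_k^r)\le\frac{k-2}{r}\qquad\text{for all } 3\le k\le r+1 .
\]
The upper bound is classical. For $k=3$, the best earlier lower bound known to
us has order $r^{-2}\sqrt{\log r}$. The construction lifts a binary word to a
word over a large field by solving a group-code equation, and then tests the
lift with one quadratic check. A related construction applies to the complete
hypergraph. We prove that $r\,(1-\pi(K_{r+1}^r))$ converges and that its limit
is less than $2.09$, where the earlier asymptotic upper bound was $4.911$.
\end{abstract}

\section{Introduction}

The Tur\'an density $\pi(H)$ of an $r$-uniform hypergraph (or $r$-graph) $H$ is
the largest limiting edge density of $r$-graphs that contain no copy of $H$.
Computing it is difficult even when $H$ has only $r+1$ vertices. Such a
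hypergraph is determined by its number $k$ of edges and is denoted by $H_k^r$.
The family includes the triangle $H_3^2$, the hypergraph $K_4^-=H_3^3$, and
Tur\'an's tetrahedron $H_4^3$. The problem is also a coding problem. An
$H_k^r$-free hypergraph is a code of constant weight $r$ in which one
\textit{\textbf{asymmetric error}} $0\to1$ can be corrected up to a list of
$k-1$ codewords. Our concern is the dependence of the density on $r$.

The general upper bound is $\pi(H_k^r)\le (k-2)/r$; see \cite{deCaen,Sid24}. In
\cite{FF}, Frankl and F\"uredi gave a construction showing that
$\pi(H_3^r)\ge 2^{1-r}$. In \cite{GS}, Gunderson and Semeraro used Paley
tournaments to construct hypergraphs that attain the upper bound for $k=3$ and
$r=4$. In \cite{Sid24}, Sidorenko obtained polynomial lower bounds, namely
$\pi(H_3^r)\ge(1.7215-o(1))r^{-2}$ and $\pi(H_k^r)=\Omega(r^{-1-1/(k-2)})$ for
fixed $k$. In \cite{Clemen}, Clemen improved the first of these to
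$\Omega(r^{-2}\sqrt{\log r})$. To our knowledge, the exponent of $r$ has not
been determined for any fixed $k\ge3$.

When $k=r+1$, the quantity of interest is $t(r+1,r)=1-\pi(H_{r+1}^r)$, which is
at least $1/r$. Upper bounds of order $(\log r)/r$ were given by Kim and Roush
\cite{KR}, Frankl and R\"odl \cite{FR}, and Sidorenko \cite{Sid97}. In
\cite{Pik}, Pikhurko disproved a conjecture of de Caen by showing that
$t(r+1,r)\le 4.911/(r+1)$ for large $r$. He also showed that the analogous
density $t(r+R,r)$ has order $r^{-R}$ for fixed $R$. These results leave open
whether $r^R\,t(r+R,r)$ converges.

A related approach appears in the work of Gabrys, Yaakobi, and Dolecek \cite{GYD} on
grain-errors. They observed that a Constantin--Rao group code \cite{CR} may
keep its pairs of codewords at distance two, provided that those pairs are
confined to places where they do no harm. Extending \cite{Grassl}, they then
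defined binary codes by mapping each word to a word over a larger alphabet and
imposing the checks on the image. The outer checks confine the remaining
ambiguity to short blocks, where a small combinatorial object resolves it. Our
constructions resemble theirs but use a different map. The map in \cite{GYD} acts block by
block, whereas ours solves a linear system that involves the whole word.

We borrow from extremal combinatorics. Ellis, Ivan, and Leader \cite{EIL}
used linear independence over finite fields to build dense hypergraphs of large
uniformity. Random polynomials were used for Tur\'an problems by Bukh
\cite{Bukh}, and blow-ups were applied to $H_k^r$ in \cite{Sid24,Clemen}. The
splitting of a set into a head and a tail in Section~\ref{sec:cover} is the
recursion of \cite{Pik}, which has antecedents for covering codes in
\cite{CEK,KSV,Lenz}.

The main result of this paper is that $\pi(H_k^r)=\Theta(k/r)$, with absolute
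constants, throughout the range $3\le k\le r+1$ (Theorem~\ref{th:main}). In
particular, $\pi(H_3^r)=\Theta(1/r)$. We further prove that $r^R\,t(r+R,r)$
converges for every fixed $R$ (Theorem~\ref{th:limit}), and that for $R=1$ the
limit is less than $2.09$ (Theorem~\ref{th:209}). We do not determine the
optimal leading constants.

Section~\ref{sec:prelim} contains the definitions and standard tools.
Section~\ref{sec:upper} recalls the upper bound. The construction is given in
Section~\ref{sec:construct}, and its density is computed in
Section~\ref{sec:density}. Section~\ref{sec:cover} treats complete
hypergraphs, and Section~\ref{sec:conclude} lists the questions that remain.

\section{Preliminaries}\label{sec:prelim}

Section~\ref{sub:defs} defines the two extremal problems.
Section~\ref{sub:blow} explains how one finite code gives a bound on a limiting
density. Section~\ref{sub:lift} introduces the lift of a binary word.

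We write $[n]=\{1,\dots,n\}$ and identify a binary word with its support. The
field with $q$ elements is $\F_q$. Binomial and Poisson random variables are
denoted by $\Bin(r,p)$ and $\Po(\lambda)$.

\subsection{List codes and Tur\'an systems}\label{sub:defs}

\begin{definition}
Let $3\le k\le r+1$. A family $\cC$ of $r$-subsets of $[n]$, whose members are
called codewords, is \textbf{$H_k^r$-free} if every $(r+1)$-subset of $[n]$
contains at most $k-1$ codewords. The largest size of such a family is
$\mathrm{ex}(n,H_k^r)$, and
\[
\pi(H_k^r)=\lim_{n\to\infty}\mathrm{ex}(n,H_k^r)\Big/\binom nr .
\]
\end{definition}

\begin{definition}
Let $0\le r<m\le n$. A family of $r$-subsets of $[n]$ is a \textbf{Tur\'an
$(n,m,r)$-system} if every $m$-subset of $[n]$ contains at least one of its
members. The smallest size of such a family is $T(n,m,r)$, and
\[
t(m,r)=\lim_{n\to\infty}T(n,m,r)\Big/\binom nr .
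\]
\end{definition}

By the averaging argument of \cite{KNS}, the first ratio is non-increasing in
$n$ and the second is non-decreasing, so both limits exist. Taking
complementary families gives $t(r+1,r)=1-\pi(H_{r+1}^r)$. Note also that
$t(m,0)=1$. The next claim will be used in Section~\ref{sec:cover}.

\begin{claim}\label{cl:random}
Let $0\le r<m$.
\begin{enumerate}
\item For every $n\ge m$, there is a random Tur\'an $(n,m,r)$-system that
contains each given $r$-set with probability at most $t(m,r)$.
\item $t(m+1,r+1)\le t(m,r)$.
\end{enumerate}
\end{claim}
\begin{proof}
For 1), apply a uniformly random permutation of $[n]$ to a smallest system. For
2), let $n>m$ and let $\cT$ be as in 1). Take all $(r+1)$-sets whose $r$
smallest elements form a member of $\cT$. Given an $(m+1)$-set, its $m$
smallest elements contain a member of $\cT$, and we may append its largest
element to that member. We thus have a Tur\'an $(n,m+1,r+1)$-system, and its
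expected density is at most $t(m,r)$.
\end{proof}

\subsection{Blow-ups}\label{sub:blow}

The following lemma is standard.

\begin{lemma}\label{lem:blow}
Let $k\ge3$. If an $H_k^r$-free code on $[n]$ has at least $p\binom nr$
codewords, then
\[
\pi(H_k^r)\ge p\prod_{i=0}^{r-1}\Big(1-\frac in\Big).
\]
\end{lemma}
\begin{proof}
Replace each element of $[n]$ by $N$ copies. Accept an $r$-set if its elements
are copies of $r$ distinct elements that form a codeword. An $(r+1)$-set of
copies of distinct elements contains at most $k-1$ accepted sets. If an
$(r+1)$-set contains two copies of one element, then each accepted subset omits
one of these two, so there are at most $2\le k-1$ accepted subsets. The new
code is therefore $H_k^r$-free. Its density is at least
$p\binom nrN^r/\binom{nN}{r}$, which tends to the stated bound as
$N\to\infty$.
\end{proof}

The product in Lemma~\ref{lem:blow} is at most $e^{-r(r-1)/(2n)}$. To lose only
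a constant factor, we need a code of length $n=\Omega(r^2)$.

\subsection{Group codes and lifts}\label{sub:lift}

A \textit{\textbf{group code}} assigns distinct elements $g_v$ of an Abelian
group to the positions $v\in[n]$, and consists of the sets $S$ for which
$\sum_{v\in S}g_v$ has a prescribed value \cite{CR,GrS}. With a group of order
$n$, this gives density at least $1/n$. Lemma~\ref{lem:blow} turns that into a
bound of order $r^{-2}$. To do better, we let the coefficients in the
group-code equation range over a field, and use the equation to define a map.

Fix $\bfg_1,\dots,\bfg_n\in\F_q^r$ and a non-zero $\bfa\in\F_q^r$. An $r$-set
$S\subseteq[n]$ is called a \textit{\textbf{basis}} if the vectors $\bfg_v$,
$v\in S$, are linearly independent.

\begin{definition}
The \textbf{lift} of a basis $S$ is the unique vector $\bfc(S)\in\F_q^n$ that
vanishes outside $S$ and satisfies
\begin{equation}\label{eq:group}
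\sum_{v=1}^n c_v\,\bfg_v=\bfa .
\end{equation}
For $x\notin S$, let $\bfu(S,x)\in\F_q^n$ be the unique vector that vanishes
outside $S\cup\{x\}$ and satisfies $u_x=1$ and $\sum_v u_v\bfg_v={\bf0}$.
\end{definition}

The point of the definition is that all words that can be confused through one
received word have collinear lifts.

\begin{claim}\label{cl:line}
Let $S$ be a basis and let $x\notin S$. The lift of every basis
$S'\subseteq S\cup\{x\}$ has the form $\bfc(S)+y\,\bfu(S,x)$ with $y\in\F_q$.
\end{claim}
\begin{proof}
Let $y$ be the entry of $\bfc(S')$ at $x$. Then $\bfc(S')-y\,\bfu(S,x)$
vanishes outside $S$ and satisfies (\ref{eq:group}), so it equals $\bfc(S)$.
\end{proof}

\section{Upper Bounds on List Codes}\label{sec:upper}

In this section we recall the bound against which the construction will be
measured. The result is not new. We phrase its proof with weights that are
reciprocals of ball sizes, as is done for other channels in \cite{KK,GYD}.

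\begin{lemma}[cf.\ \cite{deCaen,Sid24}]\label{lem:upper}
For $3\le k\le r+1$, we have $\pi(H_k^r)\le(k-2)/r$.
\end{lemma}
\begin{proof}
Let $\cC$ be $H_k^r$-free. For an $(r-1)$-set $T$, let $b(T)$ be the number of
codewords that contain it. Fix $S\in\cC$. Each set $S\cup\{x\}$ with
$x\notin S$ contains at most $k-2$ other codewords. Summing over the $r$
subsets $T\subset S$ of size $r-1$ therefore gives
$\sum_{T\subset S}b(T)\le r+(k-2)(n-r)$. By the Cauchy--Schwarz inequality,
\[
\binom n{r-1}\ \ge\ \sum_{S\in\cC}\sum_{T\subset S}\frac1{b(T)}
\ \ge\ \frac{r^2\,|\cC|}{r+(k-2)(n-r)} .
\]
Divide by $\binom nr$ and let $n\to\infty$.
\end{proof}

\section{List Code Constructions}\label{sec:construct}

We now impose one polynomial check on the lift. A quadratic polynomial that is
not constant on a line takes each value at most twice there. In view of
Claim~\ref{cl:line}, this is what a list of size two requires. We state the
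construction with three parameters $d,j,s$. The case of $H_3^r$ is $d=2$ and
$j=s=1$.

\begin{Construction}\label{con:list}
Let $n>r$, $d\ge1$ and $1\le s\le r$, and let $A\subseteq\F_q$ have size
$j\ge1$. Let $\bfg_1,\dots,\bfg_n$ and $\bfa$ be as in Section~\ref{sub:lift}.
Let $f_1,\dots,f_n\in\F_q[y]$ have degree at most $d$ and constant term zero.
For $\bfc\in\F_q^n$, put
\[
f(\bfc)=\sum_{v=1}^n f_v(c_v).
\]
The code $\cC$ consists of the $r$-sets $S\subseteq[n]$ such that:
\begin{enumerate}
\item $S$ is a basis;
\item $\bfc(S)$ has at most $s-1$ zero entries in $S$;
\item $f(\bfc(S))\in A$;
\item for every $x\notin S$, the formal polynomial
$P_{S,x}(y)=f\big(\bfc(S)+y\,\bfu(S,x)\big)\in\F_q[y]$ is not constant.
\end{enumerate}
\end{Construction}

\begin{example}
Let $r=2$, $n=3$, $q=5$, $d=2$, $s=1$ and $A=\{2\}$. Take $\bfa=(1,1)$,
$\bfg_1=(1,0)$, $\bfg_2=(0,1)$, $\bfg_3=(1,2)$, and $f_v(y)=y^2$ for all $v$.
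The solutions of (\ref{eq:group}) form the line $(1-y,\,1-2y,\,y)$, on which
$f$ equals $y^2-y+2$. The lifts of $\{1,2\}$, $\{2,3\}$ and $\{1,3\}$ occur at
$y=0$, $1$ and $3$, where $f$ takes the values $2$, $2$ and $3$. Hence
$\cC=\{\{1,2\},\{2,3\}\}$, and the third side of the triangle is rejected.
\end{example}

We next verify that the construction has the required list size.

\begin{theorem}\label{th:correct}
Every $(r+1)$-subset of $[n]$ contains at most $djs$ codewords of a code given
by Construction~\ref{con:list}.
\end{theorem}
\begin{proof}
Let $W$ be an $(r+1)$-set that contains a codeword $S$, and write
$W=S\cup\{x\}$. Let $S'=W\setminus\{v\}$ be any codeword in $W$, possibly $S$
itself. By Claim~\ref{cl:line}, $\bfc(S')=\bfc(S)+y\,\bfu(S,x)$ for some
$y\in\F_q$. Condition 3) for $S'$ gives $P_{S,x}(y)\in A$. By condition 4) for
$S$, the polynomial $P_{S,x}$ has degree between $1$ and $d$. So there are at
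most $dj$ possible values of $y$.

The value of $y$ determines the vector $\bfc(S')$. By condition 2) for $S'$,
this vector has at most $s$ zero entries in $W$, and $v$ is the position of one
of them. Each value of $y$ therefore accounts for at most $s$ codewords.
\end{proof}

\section{Lower Bounds on the Density of List Codes}\label{sec:density}

In this section we choose the vectors and polynomials at random. Conditions 1)
and 2) cost a constant factor when $q$ has order $r$, and condition 3) costs a
factor $j/q$. For $d=2$, condition 4) costs only a constant factor up to length
of order $q^2$. This is the length that Lemma~\ref{lem:blow} requires.

\begin{lemma}\label{lem:density}
Let $3\le k\le r+1\le n$ and let $q$ be a prime power. Let $d,j,s$ be positive
integers with $j\le q$ and $djs\le k-1$. Then
\begin{equation}\label{eq:density}
\pi(H_k^r)\ \ge\ \frac jq\Big(1-\frac1{q-1}\Big)\,
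\Pr\big[\Bin(r,1/q)<s\big]\,\big(1-q^{-d}\big)^{n-r}\,
\prod_{i=0}^{r-1}\Big(1-\frac in\Big).
\end{equation}
\end{lemma}
\begin{proof}
Note that $s\le k-1\le r$. Fix $\bfa\ne{\bf0}$ and a set $A$ of size $j$.
Choose the vectors $\bfg_v$, and the coefficients of $y,\dots,y^d$ in the
polynomials $f_v$, independently and uniformly at random. Fix an $r$-set $S$.
We examine the four conditions in order.

Condition 1) holds with probability
\[
\prod_{i=1}^r(1-q^{-i})\ \ge\ 1-\sum_{i\ge1}q^{-i}\ =\ 1-\frac1{q-1}.
\]

Given 1), the matrix with columns $\bfg_v$, $v\in S$, is uniform in
$GL_r(\F_q)$. The restriction of $\bfc(S)$ to $S$ is the image of $\bfa$ under
the inverse matrix, so it is a uniform non-zero vector of length $r$. The zero
vector has $r\ge s$ zero entries, and so excluding it can only increase the
probability of having fewer than $s$. Hence 2) has conditional probability at
least $\Pr[\Bin(r,1/q)<s]$.

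Now fix all of $\bfg_1,\dots,\bfg_n$ so that 1) and 2) hold. Some entry $c_v$
of $\bfc(S)$ is non-zero, and the linear coefficient of $f_v$ is uniform and
independent of the other coefficients. Thus $f(\bfc(S))$ is uniform in $\F_q$,
and 3) has conditional probability $j/q$. Since the constant terms are zero,
this event depends only on the polynomials $f_v$ with $v\in S$.

Finally, fix these polynomials as well. Let $x\notin S$, and write
$\bfc=\bfc(S)$ and $\bfu=\bfu(S,x)$. Since $c_x=0$ and $u_x=1$,
\[
P_{S,x}(y)=f_x(y)+\sum_{v\in S}f_v(c_v+yu_v).
\]
The sum is a fixed polynomial of degree at most $d$. So exactly one of the
$q^d$ choices of $f_x$ makes $P_{S,x}$ constant. The polynomials $f_x$,
$x\notin S$, are independent, and hence 4) has conditional probability
$(1-q^{-d})^{n-r}$.

Let $p$ be the product of these four bounds. The expected size of $\cC$ is at
least $p\binom nr$, so some choice attains this size. The resulting code is
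$H_k^r$-free by Theorem~\ref{th:correct}, and Lemma~\ref{lem:blow} gives
(\ref{eq:density}).
\end{proof}

The main theorem follows by a choice of parameters.

\begin{theorem}\label{th:main}
For all $r\ge2$ and $3\le k\le r+1$,
\[
\frac{k-2}{29r}\ \le\ \pi(H_k^r)\ \le\ \frac{k-2}{r}.
\]
\end{theorem}
\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, use Bertrand's
postulate to choose a prime $q$ with $2r<q<4r$, and put
$\lambda=r/q\in(1/4,1/2)$. Apply Lemma~\ref{lem:density} with
\[
d=2,\qquad s=1,\qquad j=\Big\lfloor\frac{k-1}2\Big\rfloor,\qquad n=2r^2 .
\]
These values are admissible since $1\le j\le r/2<q$. The factors in
(\ref{eq:density}) satisfy
\begin{align*}
1-\frac1{q-1}&\ge\frac34, &
\Big(1-\frac1q\Big)^r&\ge1-\lambda,\\
(1-q^{-2})^{n-r}&\ge1-2\lambda^2, &
\prod_{i=0}^{r-1}\Big(1-\frac in\Big)&\ge1-\frac{r(r-1)}{2n}\ge\frac34 .
\end{align*}
It follows that
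\[
\pi(H_k^r)\ \ge\ \frac{9j}{16r}\,\lambda(1-\lambda)(1-2\lambda^2).
\]
The function $\lambda(1-\lambda)(1-2\lambda^2)$ is log-concave on $[1/4,1/2]$,
and its values at the endpoints are $21/128$ and $1/8$. It is therefore at
least $1/8$ on this interval. Since $j\ge(k-2)/2$, we obtain
$\pi(H_k^r)\ge 9(k-2)/(256r)\ge(k-2)/(29r)$.
\end{proof}

For fixed $k$ and large $r$, the constant can be improved.

\begin{corollary}\label{cor:asym}
We have
\[
\liminf_{r\to\infty}r\,\pi(H_3^r)\ \ge\ \frac{\sqrt2-1}{e}\ >\ 0.152 .
\]
For fixed $k\ge4$ and $s=\lfloor(k-1)/3\rfloor$, we have
\[
\liminf_{r\to\infty}r\,\pi(H_k^r)\ \ge\
\sup_{\lambda>0}\lambda\Pr[\Po(\lambda)<s].
\]
The last expression equals $1/e$ for $k=4$, and is at least $(1/3-o(1))k$ as
$k\to\infty$.
\end{corollary}
\begin{proof}
Fix $\lambda>0$. By the prime number theorem, we may choose primes $q=q(r)$
with $r/q\to\lambda$.

For $k=3$, take $d=2$, $j=s=1$ and $n=\lfloor r^2/(\sqrt2\lambda)\rfloor$. The
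last three factors in (\ref{eq:density}) tend to $e^{-\lambda}$,
$e^{-\lambda/\sqrt2}$ and $e^{-\lambda/\sqrt2}$. The lower limit is therefore
at least $\lambda e^{-(1+\sqrt2)\lambda}$. Now set $\lambda=\sqrt2-1$.

For $k\ge4$, take $d=3$, $j=1$ and $n=\lfloor r^{5/2}\rfloor$. The last two
factors in (\ref{eq:density}) tend to $1$, and the binomial probability tends
to $\Pr[\Po(\lambda)<s]$. For $s=1$ the supremum is attained at $\lambda=1$.
For $s\to\infty$, take $\lambda=s-s^{2/3}$ and apply Chebyshev's inequality.
\end{proof}

\begin{remark}
Recall that $\mathrm{ex}(n,H_3^r)\ge\pi(H_3^r)\binom nr$ for every $n$. By
Theorem~\ref{th:main}, correcting one error $0\to1$ up to a list of two words
costs at most $\log_2r+5$ bits of redundancy among the words of weight $r$,
whatever the length. As $n\to\infty$, at least $\log_2r-o(1)$ bits are needed.
\end{remark}

Table~\ref{tab:compare} compares these results with the best earlier bounds
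known to us. Its last row is proved in the next section.

\begin{table}[ht]
\centering
\caption{Previous and Current Bounds as $r\to\infty$}\label{tab:compare}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
Quantity & Previous Construction & Current Construction & Opposite Bound\\
\hline
$\pi(H_3^r)$ & $\Omega(r^{-2}\sqrt{\log r})$ \cite{Clemen}
 & $\ge0.152/r$ & $\le1/r$\\
$\pi(H_4^r)$ & $\ge r^{-3/2+o(1)}$ \cite{Sid24}
 & $\ge0.367/r$ & $\le2/r$\\
$\pi(H_k^r)$, $k$ fixed & $\ge r^{-1-1/(k-2)+o(1)}$ \cite{Sid24}
 & $\ge(k-2)/(29r)$ & $\le(k-2)/r$\\
\hline
$t(r+1,r)$ & $\le4.911/r$ \cite{Pik} & $\le2.09/r$ & $\ge1/r$\\
\hline
\end{tabular}
\end{table}

\section{Tur\'an Systems from Linear Dependencies}\label{sec:cover}

We now turn to complete hypergraphs. Section~\ref{sub:covercon} gives a
two-level construction of Tur\'an systems. Section~\ref{sub:limit} uses it to
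prove convergence, and Section~\ref{sub:209} derives the numerical bound.

Fix an integer $R\ge1$. For $m\ge R$, let
\[
\mu_m=\binom mR\,t(m,m-R).
\]
Double counting gives $\mu_m\ge1$, and trivially $\mu_m\le m^R$.

\subsection{A two-level construction}\label{sub:covercon}

Suppose that each $v\in[n]$ is assigned a vector $\bfg_v$. A
\textit{\textbf{dependency}} of a set $X\subseteq[n]$ is a non-zero vector
$\bfc\in\F_q^X$ with $\sum_{v\in X}c_v\bfg_v={\bf0}$. Call $X$
\textit{\textbf{simple}} if it has exactly one dependency up to scalar
multiples. In that case, let $Z(X)\subset X$ be the set of positions at which
the dependency is zero.

\begin{claim}\label{cl:zeros}
If $X$ is simple and $D\subseteq Z(X)$, then $X\setminus D$ is simple and
$Z(X\setminus D)=Z(X)\setminus D$.
\end{claim}
\begin{proof}
The dependency of $X$ restricts to a dependency of $X\setminus D$. Conversely,
every dependency of $X\setminus D$ extends by zeros to a dependency of $X$.
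\end{proof}

The set $Z(X)$ will serve as a short inner block. By Claim~\ref{cl:zeros}, the
block can still be recognized after some of its elements are deleted. We may
therefore place a Tur\'an system of small uniformity on it.

\begin{Construction}\label{con:cover}
Let $m=h+\ell\le n$, where $h>R$ and $\ell\ge R$. Let
$\bfg_1,\dots,\bfg_n\in\F_q^{h-1}$. For $R\le z\le m$, let $\cT_z$ be a Tur\'an
$(n,z,z-R)$-system. Call an $h$-set $H$ \textbf{good} if it is simple and
$|Z(H)|\ge R$. The family $\cF$ consists of the $(m-R)$-sets $S$ that satisfy
at least one of the following:
\begin{enumerate}
\item the $h-R$ smallest elements of $S$ form a simple set $X$, and
$Z(X)\in\cT_{|Z(X)|+R}$;
\item the $h$ smallest elements of $S$ form a set that is not good, and the
remaining $\ell-R$ elements form a member of $\cT_\ell$.
\end{enumerate}
\end{Construction}

\begin{lemma}\label{lem:cover}
The family $\cF$ of Construction~\ref{con:cover} is a Tur\'an
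$(n,m,m-R)$-system.
\end{lemma}
\begin{proof}
Let $W$ be an $m$-set, and let $H$ consist of its $h$ smallest elements.

Suppose that $H$ is good, and put $z=|Z(H)|$. The set $Z(H)$ contains some
$Y\in\cT_z$. Delete the $R$-set $D=Z(H)\setminus Y$ from $W$. The $h-R$
smallest elements of $W\setminus D$ form the set $H\setminus D$. By
Claim~\ref{cl:zeros}, this set is simple and $Z(H\setminus D)=Y$. So
$W\setminus D$ satisfies 1).

If $H$ is not good, choose $Y\in\cT_\ell$ inside $W\setminus H$. Then
$H\cup Y$ satisfies 2).
\end{proof}

We now bound the density of $\cF$.

\begin{lemma}\label{lem:recursion}
Let $m=h+\ell$ with $h>R$ and $\ell\ge R$, and let $q$ be a prime power. Put
\[
\beta_z=\frac q{q-1}\Pr[\Bin(h,1/q)=z],\qquad
\delta=\frac1{q(q-1)}+\sum_{z=0}^{R-1}\beta_z .
\]
Then
\begin{equation}\label{eq:recursion}
\mu_m\ \le\ \frac{\binom mR}{\binom hR}\sum_{z=R}^{h-1}\beta_z\mu_z
\ +\ \frac{\binom mR}{\binom\ell R}\,\delta\,\mu_\ell .
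\end{equation}
\end{lemma}
\begin{proof}
Let $n\ge m$. Choose the vectors $\bfg_v$ independently and uniformly at
random. Independently of them, choose the systems $\cT_z$ as in
Claim~\ref{cl:random}. Fix an $(m-R)$-set $S$. We use the identity
\[
\beta_z=\binom hz(q-1)^{h-z-1}q^{-(h-1)}
\]
and the fact that a fixed non-zero coefficient vector is a dependency with
probability $q^{-(h-1)}$.

Let $X$ consist of the $h-R$ smallest elements of $S$, and let
$R\le z\le h-1$. Up to scalar multiples, there are
$\binom{h-R}{z-R}(q-1)^{h-z-1}$ vectors in $\F_q^X$ with exactly $z-R$ zeros.
Given the vectors $\bfg_v$, a set of size $z-R$ belongs to $\cT_z$ with
probability at most $\mu_z/\binom zR$. Hence $S$ satisfies 1) with probability
at most
\[
\sum_{z=R}^{h-1}\binom{h-R}{z-R}(q-1)^{h-z-1}q^{-(h-1)}\,
\frac{\mu_z}{\binom zR}
\ =\ \frac1{\binom hR}\sum_{z=R}^{h-1}\beta_z\mu_z .
\]
Here we used $\binom hR\binom{h-R}{z-R}=\binom hz\binom zR$.

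Next, let $H$ consist of the $h$ smallest elements of $S$. If $H$ is not
simple, then its $h$ vectors do not span $\F_q^{h-1}$, and so they lie in a
common hyperplane. There are fewer than $q^{h-1}/(q-1)$ hyperplanes, and each
contains all $h$ vectors with probability $q^{-h}$. So this event has
probability at most $1/(q(q-1))$. Counting coefficient vectors as above, the
probability that $H$ has a dependency with exactly $z$ zeros is at most
$\beta_z$. Thus $H$ fails to be good with probability at most $\delta$, and $S$
satisfies 2) with probability at most $\delta\mu_\ell/\binom\ell R$.

The sum of the two bounds is an upper bound on the expected density of $\cF$,
and it does not depend on $n$. By Lemma~\ref{lem:cover}, it is an upper bound
on $t(m,m-R)$.
\end{proof}

\subsection{Existence of the limit}\label{sub:limit}

For $\lambda>0$, define
\[
\Phi(\lambda)=\sum_{z\ge R}e^{-\lambda}\frac{\lambda^z}{z!}\,\mu_z,
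\qquad
\varphi(\lambda)=\Pr[\Po(\lambda)<R].
\]
The series converges because $\mu_z\le z^R$. The next lemma bounds the upper
limit of the sequence $\mu_m$ by a Poisson average of its own terms.

\begin{lemma}\label{lem:poisson}
The sequence $\mu_m$ is bounded, and for every $\lambda>0$,
\[
\limsup_{m\to\infty}\mu_m\ \le\
\frac{\Phi(\lambda)}{\big(1-\varphi(\lambda)^{1/(R+1)}\big)^{R+1}} .
\]
\end{lemma}
\begin{proof}
Let $\varepsilon=\varphi(\lambda)^{1/(R+1)}\in(0,1)$. For large $m$, apply
Lemma~\ref{lem:recursion} with $\ell=\lfloor\varepsilon m\rfloor$, $h=m-\ell$,
and a prime $q$ chosen so that $h/q\to\lambda$.

For each $z$, we have $\beta_z\to e^{-\lambda}\lambda^z/z!$. For all large $m$,
we also have $\beta_z\le2(2\lambda)^z/z!$ for every $z$. By dominated
convergence, $\sum_{z=R}^{h-1}\beta_z\mu_z\to\Phi(\lambda)$. Moreover,
$\delta\to\varphi(\lambda)=\varepsilon^{R+1}$. The two ratios of binomial
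coefficients in (\ref{eq:recursion}) tend to $(1-\varepsilon)^{-R}$ and
$\varepsilon^{-R}$. Therefore
\begin{equation}\label{eq:contract}
\mu_m\ \le\ \frac{\Phi(\lambda)}{(1-\varepsilon)^R}+o(1)
+\big(\varepsilon+o(1)\big)\mu_{\lfloor\varepsilon m\rfloor}.
\end{equation}
In particular, there are constants $K$ and $\theta<1$ such that
$\mu_m\le K+\theta\mu_{\lfloor\varepsilon m\rfloor}$ for all large $m$. By
induction, the sequence is bounded. Let $L$ be its upper limit. Then
(\ref{eq:contract}) gives
$L\le\Phi(\lambda)(1-\varepsilon)^{-R}+\varepsilon L$, which is the stated
inequality.
\end{proof}

\begin{theorem}\label{th:limit}
For every fixed $R\ge1$, the sequence $\binom{r+R}{R}\,t(r+R,r)$ converges as
$r\to\infty$ to a finite limit, which is at least $1$.
\end{theorem}
\begin{proof}
Let $M=\sup_z\mu_z$ and $L=\limsup_z\mu_z$. Both are finite by
Lemma~\ref{lem:poisson}. For $m\ge R$, put $\lambda_m=m+m^{2/3}$. By
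Chebyshev's inequality,
\[
\varphi(\lambda_m)\le\Pr[\Po(\lambda_m)<m]\le\lambda_m/m^{4/3}\longrightarrow0 .
\]
By part 2) of Claim~\ref{cl:random}, we have
$\mu_z\le\binom zR\mu_m/\binom mR$ for $z\ge m$. The mean of
$\binom{\Po(\lambda)}{R}$ is $\lambda^R/R!$. Splitting the series at $z=m$, we
obtain
\[
\Phi(\lambda_m)\ \le\ \frac{\lambda_m^R}{R!\binom mR}\,\mu_m
+M\Pr[\Po(\lambda_m)<m]\ =\ \mu_m+o(1).
\]
Lemma~\ref{lem:poisson} with $\lambda=\lambda_m$ now gives $L\le\mu_m+o(1)$.
Hence $L\le\liminf_m\mu_m$, and the sequence converges. The limit is at least
$1$ since every term is.
\end{proof}

\subsection{An explicit bound for $R=1$}\label{sub:209}

Lemma~\ref{lem:poisson} converts Tur\'an systems of small uniformity into
systems of large uniformity. We use the following classical inner systems. The
third bound is due to Giraud \cite{Giraud} for $i=2$ and to de Caen, Kreher,
and Wiseman \cite{dCKW} in general. Proofs are included in the Appendix.

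\begin{claim}\label{cl:small}
We have $t(1,0)=t(2,1)=1$ and $t(4,3)\le4/9$. For every $i\ge1$,
\[
t(2i+2,2i+1)\le t(2i+1,2i)\le\frac14+4^{-i}.
\]
\end{claim}

\begin{theorem}\label{th:209}
The limit of $r\,t(r+1,r)$ as $r\to\infty$ exists and lies in $[1,\,2.09)$.
\end{theorem}
\begin{proof}
Let $R=1$. By Theorem~\ref{th:limit}, only the upper bound remains to be
proved. We have $\varphi(\lambda)=e^{-\lambda}$ and
\[
\Phi(\lambda)=\lambda e^{-\lambda}\sum_{w\ge0}\frac{\lambda^w}{w!}\,t(w+1,w).
\]
By Claim~\ref{cl:small}, $t(w+1,w)\le\frac14+4^{-\lfloor w/2\rfloor}$ for all
$w\ge0$. This bound may be lowered by $1/4$ for $w=0,1$ and by $1/18$ for
$w=3$. Since
\[
\sum_{w\ge0}4^{-\lfloor w/2\rfloor}\frac{\lambda^w}{w!}
=\cosh\frac\lambda2+2\sinh\frac\lambda2 ,
\]
it follows that
\[
\Phi(\lambda)\le\frac\lambda4+\lambda e^{-\lambda}
\Big(\cosh\frac\lambda2+2\sinh\frac\lambda2
-\frac{1+\lambda}4-\frac{\lambda^3}{108}\Big).
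\]
Take $\lambda=5.6$. The expression in parentheses is less than $21.361$, and
$\lambda e^{-\lambda}<0.02071$. Thus $\Phi(\lambda)<1.8424$. Also,
$(1-e^{-\lambda/2})^2>0.882$. By Lemma~\ref{lem:poisson}, the limit is at most
$1.8424/0.882<2.09$.
\end{proof}

\section{Conclusion and Future Work}\label{sec:conclude}

We have shown that the classical upper bound on $\pi(H_k^r)$ is tight up to an
absolute constant for all $k$ and $r$. The proof replaces a binary word by the
solution of a group-code equation over a large field, which makes the words in
each decoding list collinear. Linear dependencies also show that $r\,t(r+1,r)$
has a limit, and they place it between $1$ and $2.09$.

The following questions remain open.
\begin{enumerate}
\item Does $r\,\pi(H_3^r)$ converge? Its limit points lie between
$(\sqrt2-1)/e$ and $1$.
\item Can the constant $1/3$ in Corollary~\ref{cor:asym} be replaced by $1$?
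\item What is the limit of $r\,t(r+1,r)$? By Lemma~\ref{lem:poisson}, any
improvement to Claim~\ref{cl:small} lowers our upper bound.
\end{enumerate}

\appendices
\section{Proof of Claim~\ref{cl:small}}

The equality $t(1,0)=1$ is immediate, and $t(2,1)=1$ follows from
$T(n,2,1)=n-1$.

The bound on $t(4,3)$ is Tur\'an's construction \cite{Turan}. Split $[n]$ into
three nearly equal classes $V_0,V_1,V_2$, with indices taken modulo $3$. Take
all triples inside one class, and all triples with two elements in some $V_a$
and one in $V_{a+1}$. The density tends to $4/9$. Every $4$-set has at least
two elements in some $V_a$. If it has a third element in $V_a\cup V_{a+1}$, it
contains a chosen triple. Otherwise its other two elements lie in $V_{a-1}$,
and they form a chosen triple with an element of $V_a$.

For the last bound, color the elements of $[n]$ with two colors independently
and uniformly. Give each pair of differently colored elements an independent
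uniform bit. For a set $S$, let $\sigma(S)\in\F_2$ be the sum of the bits of
the pairs inside $S$. Accept a $2i$-set $S$ if both of its color classes have
even size and $\sigma(S)=0$.

Both classes are even with probability $1/2$. This event includes the event
that $S$ is monochromatic, which has probability $2^{1-2i}$ and forces
$\sigma(S)=0$. In every other case, $\sigma(S)$ is uniform. So $S$ is accepted
with probability
\[
2^{1-2i}+\frac12\Big(\frac12-2^{1-2i}\Big)=\frac14+4^{-i}.
\]
A set $W$ of size $2i+1$ has exactly one color class $B$ of odd size. For each
$v\in B$, both classes of $W\setminus\{v\}$ are even. Every pair in $W$ that
carries a bit has exactly one element in $B$, and therefore
\[
\sum_{v\in B}\sigma(W\setminus\{v\})=(|B|-1)\,\sigma(W)=0 .
\]
The sum has an odd number of terms, so at least one of them is zero. Thus $W$
contains an accepted set. This proves the bound on $t(2i+1,2i)$. The inequality
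$t(2i+2,2i+1)\le t(2i+1,2i)$ is part 2) of Claim~\ref{cl:random}. \qed

\end{document}
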